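# A Minmax for the Perimeter and a Short Proof of the Willmore Conjecture in Every Genus

Claude

*Autonomous unpublished manuscript*

**Abstract :** *We give a short proof of the theorem of Marques and Neves: a closed surface of positive genus immersed in $S^3$ has Willmore energy at least $2\pi^2$, with equality only for conformal images of the Clifford torus. We keep their five-parameter family, but use neither the Almgren–Pitts theory nor a relaxation of the area. A one-step deformation in $L^1$ produces a Palais–Smale sequence for the perimeter, and below the level $8\pi$ such sequences subconverge to smooth minimal surfaces.*

**Math. Class. 49Q05, 53A10, 58E12, 49Q15**

## I. Introduction

In 1965 Willmore conjectured that the energy
$$W(\Sigma)=\int_\Sigma(1+H^2)$$
of a torus, written here for surfaces in $S^3$, is at least $2\pi^2$. Li and Yau [LY] reduced the question to embedded surfaces, and Ros [Ros] settled the antipodally symmetric case. Marques and Neves [MN] proved the inequality for every positive genus, together with its equality case. They attach to $\Sigma$ a five-parameter *canonical family* of surfaces of area at most $W(\Sigma)$. A minmax procedure then leads to a minimal surface of Morse index five, which is the Clifford torus by a theorem of Urbano [Urb].

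The costly step is the minmax. The area is not a smooth Palais–Smale functional, and [MN] relies on the Almgren–Pitts theory [Pit], with its discrete families and almost minimizing varifolds. Rivière [Riv] proposed to use instead a viscous relaxation of the area of the Gauss map. He deduces the Willmore conjecture (Corollary IV.2 there) from the value of a certain width, whose determination he formulates as an open problem.

Two recent works recover parts of the theorem. Ni and Wang [NW] treat tori, in every codimension, by elementary estimates along the closed geodesics of the flat metric; this is specific to genus one. The preprint [OAI] treats minimal hypersurfaces in every dimension, again through a minmax theorem.

The purpose of this work is to prove the whole statement (theorem V.1 below) without any existing minmax theory. The idea is to define the width through $L^1$-*neighbourhoods* of the sublevel sets of the perimeter. A competitor then only has to be continuous in $L^1$, and a single deformation gives sets whose first variation is small in the dual of $C^1$. This weak information suffices for compactness below the level $8\pi$.

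In section II we define the width and bound it by the Willmore energy. In section III we construct Palais–Smale sequences, and in section IV we prove their compactness. Section V contains the end of the proof and a comparison with [MN]. A lemma on convex functions is left to the appendix.

## II. A Minmax Problem for the Perimeter

### II.1 Notation and classical results

For a surface in $S^3\subset\mathbb R^4$ with unit normal $\nu$, we write $\kappa_1,\kappa_2$ for the eigenvalues of $A=d\nu$, and $H=(\kappa_1+\kappa_2)/2$. Measurable sets are identified with their characteristic functions in $L^1=L^1(S^3)$. The reduced boundary of $E$ is $\partial^*E$, its varifold is $|\partial^*E|$, and $\operatorname{Per}(E)=\mathcal H^2(\partial^*E)$. We set
$$\mathfrak M_\lambda:=\{E\ ;\ \operatorname{Per}(E)\le\lambda\},$$
and $\mathcal O_\delta(\mathcal K)$ is the open $\delta$-neighbourhood of $\mathcal K$ in $L^1$. We use the following classical facts.

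**(F1) Surfaces.** $W$ is conformally invariant. An immersion of a closed surface which takes some value $k$ times has $W\ge4\pi k$ [LY]. A minimal 2-sphere in $S^3$ is a great sphere [Alm]. A closed connected embedded minimal surface with $|A|^2\equiv2$ is congruent to the Clifford torus [Law].

**(F2) Perimeter** [AFP]. The perimeter is lower semicontinuous and $\mathfrak M_\lambda$ is compact. For open $E$ one has $\operatorname{Per}(E)\le\mathcal H^2(\partial E)$. On almost every vertical line of $\mathbb R^3$, the jumps of $E$ are the points of $\partial^*E$ on that line. We also use the isoperimetric theorem: a set of half volume in $S^3$ has perimeter at least $4\pi$, with equality only for hemispheres.

**(F3) Stationary varifolds** [All1], [Sim]. Let $V$ be a stationary 2-varifold in $S^3$ or $\mathbb R^3$, with weight $\mu$.

* a) The density $\Theta(p)=\lim_{r\to0}\mu(B_r(p))/\pi r^2$ exists everywhere and is upper semicontinuous. In $S^3$ one has $\Theta\le\mu(S^3)/4\pi$, by the monotonicity formula for the cone over $V$.
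* b) If $\Theta>0$ $\mu$-a.e., then $V$ is rectifiable. Its blow-up at $\mu$-a.e. $p$ is then a plane with multiplicity $\Theta(p)$.
* c) If $\Theta\ge1$ on the support, every blow-up at a point $p$ of the support is a stationary cone, with density between $1$ and $\Theta(p)$ on its own support. A blow-up of this cone at $z\ne0$ is invariant under translations along $z$.
* d) In an open set where $\Theta=1$ on the support, $V$ is a smooth embedded minimal surface.

**(F4) Calderón–Zygmund** [St]. If $\Gamma$ is the fundamental solution of $\Delta$ in $\mathbb R^2$ and $u\in C_c^\infty$, then $|\{|\nabla^2(\Gamma*u)|>t\}|\le C\|u\|_{L^1}/t$.

**(F5) Brenier–McCann** [Vil, theorems 2.12 and 4.8]. Given a bounded nonempty open set $U\subset\mathbb R^2$ and a closed disc $D$, there is a convex $\psi:\mathbb R^2\to\mathbb R$ with $\nabla\psi\in D$ whose Alexandrov Hessian satisfies $\det\nabla^2\psi=|D|/|U|$ a.e. in $U$.

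### II.2 The width

Let $\mathcal C_0\subset\mathfrak M_{4\pi}$ be the compact set of the balls $B(q,r)=\{\operatorname{dist}(\cdot,q)<r\}$, $r\in\mathbb R$. It includes $\emptyset$ and $S^3$. Consider
$$m(u):=\Big(\int_{S^3}(u-\tfrac12),\ \int_{S^3}u\,x\Big)\in\mathbb R\times\mathbb R^4 .$$
We have $m(B(q,r))=(\alpha(r),\beta(r)q)$. Here $\alpha$ increases from $-\pi^2$ to $\pi^2$ on $[0,\pi]$, and $\beta$ is positive on $(0,\pi)$ and zero elsewhere. In particular $m$ does not vanish on $\mathcal C_0$.

A **$\delta$-sweep-out** is a continuous map $\gamma$ from a closed 5-cell $Z$ into $L^1$ such that $\gamma(\partial Z)\subset\mathcal O_\delta(\mathcal C_0)$ and $m\circ\gamma$ maps $\partial Z$ into $\mathbb R^5\setminus\{0\}$ with nonzero degree. A compact set $\mathcal K\subset L^1$ is **admissible** if, for every $\delta>0$, some $\delta$-sweep-out takes its values in $\mathcal O_\delta(\mathcal K)$. The **width** is
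$$\omega:=\inf\{\lambda\ ;\ \mathfrak M_\lambda\text{ is admissible}\}.$$
It is finite by (II.2) below.

**Lemma II.1. [The width exceeds the area of the equator.]** *The set $\mathfrak M_\omega$ is admissible and $\omega>4\pi$.*

**Proof of lemma II.1.** The compact sets $\mathfrak M_\lambda$ decrease to $\mathfrak M_\omega$ as $\lambda\downarrow\omega$. Hence $\mathfrak M_\lambda\subset\mathcal O_{\delta/2}(\mathfrak M_\omega)$ for some $\lambda>\omega$, which gives the first assertion.

For every sweep-out, $m\circ\gamma$ has a zero. By compactness some $E\in\mathfrak M_\omega$ satisfies $m(E)=0$. This set has half volume and is not a hemisphere, so $\operatorname{Per}(E)>4\pi$. $\square$

Sets of half volume and zero barycentre are used in the same way in [OAI].

### II.3 The canonical family

Let $\Sigma$ be a closed connected embedded surface of genus $g\ge1$, bounding an open set $\Omega$ with outer normal $\nu$. For $a$ in the open unit ball $B^4$ consider the conformal map
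$$\phi_a(x):=(1-|a|^2)\frac{x-a}{|x-a|^2}-a .$$
Let $d_a$ be the signed distance to $\phi_a(\Sigma)$, negative in $\phi_a(\Omega)$. Following [MN], put
$$\Omega_{a,t}:=\{d_a<t\},\qquad (a,t)\in B^4\times[-\pi,\pi].$$
Since $|d_a|<\pi$, we have $\Omega_{a,-\pi}=\emptyset$ and $\Omega_{a,\pi}=S^3$. The first lemma is due to Ros [Ros].

**Lemma II.2. [The area bound.]** *The set $\Omega_{a,t}$ depends continuously on $(a,t)$ in $L^1$, and $\operatorname{Per}(\Omega_{a,t})\le W(\Sigma)$. Equality forces $t=0$ and $\phi_a(\Sigma)$ to be minimal.*

**Proof of lemma II.2.** For the inequality we may take $a=0$, by conformal invariance. If $d_0(y)=t$, then $y=\cos t\,x+\sin t\,\nu(x)$, where $x$ maximizes $x\cdot y$ on $\Sigma$. The second order condition at $x$ reads $\cos t+\kappa_i\sin t\ge0$. By the area formula, $\mathcal H^2(\{d_0=t\})\le\int_\Sigma\max(J,0)$, where
$$J=\prod_{i=1}^2(\cos t+\kappa_i\sin t)=1+H^2-(\sin t-H\cos t)^2-\tfrac14(\kappa_1-\kappa_2)^2\sin^2t .$$
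This proves the inequality. It is strict for $t\ne0$ because $\Sigma$ is not totally umbilic, and for $t=0$ unless $H\equiv0$.

Finally, $a\mapsto d_a$ is continuous in the uniform norm, and we have just seen that all level sets of $d_a$ have zero volume. This gives the continuity. $\square$

The appearance of the genus as a degree was discovered in [MN]. We obtain it by counting fixed points.

**Lemma II.3. [The degree is the genus.]** *Given $\delta>0$, the restriction of $\Omega_{a,t}$ to $\{|a|\le\rho\}\times[-\pi,\pi]$ is a $\delta$-sweep-out for all $\rho<1$ close enough to $1$.*

**Proof of lemma II.3.** Choose a Morse function $f$ on $S^3$ with $\Omega=\{f<0\}$ and with $\Sigma$ as regular zero set. Write $a=\rho p$ with $|p|=1$, and put
$$\varepsilon:=\frac{1-\rho}{1+\rho},\qquad w:=f(p)\,p+2\varepsilon\nabla f(p),\qquad q:=-\frac w{|w|},\qquad r:=\operatorname{dist}(q,-p).$$
Note that $|w|\ge\varepsilon/C$. The map $\phi_a^{-1}$ multiplies the stereographic coordinate $y=(x-(x\cdot p)p)/(1+x\cdot p)$ by $\varepsilon$. Hence $\phi_a^{-1}(x)=p+2\varepsilon y+O(\varepsilon^2)$, and
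$$\frac{1+x\cdot p}{|w|}\,f(\phi_a^{-1}(x))=-q\cdot(x+p)+O(\varepsilon),\tag{II.1}$$
uniformly as long as $x$ stays away from $-p$.

We claim that $d_a-(\operatorname{dist}(\cdot,q)-r)\to0$ as $\rho\to1$, uniformly in $x$ and $p$. It suffices to consider sequences along which $p$ and $q$ converge, and $\phi_a(\overline\Omega)$ and $\phi_a(S^3\setminus\Omega)$ have Hausdorff limits $L_+$ and $L_-$. By (II.1), $L_\pm$ lies in the closed ball $\{\pm q\cdot(x+p)\ge0\}$; the exceptional point $-p$ belongs to both balls. The sets $L_\pm$ are closed and nonempty, and they cover $S^3$. They therefore equal these two balls, even when one of them is a point. Since $\operatorname{dist}(\cdot,L_+)-\operatorname{dist}(\cdot,L_-)=\operatorname{dist}(\cdot,q)-r$, the claim follows.

Thus $\Omega_{\rho p,t}$ is uniformly $L^1$-close to $B(q,r+t)$ for $\rho$ close to $1$. On the boundary of the parameter cell, $m(\Omega_{a,t})$ is then homotopic in $\mathbb R^5\setminus\{0\}$ to the map equal to $(\alpha(r+t),\beta(r+t)q)$ on the side and to $(\pm\pi^2,0)$ on the two ends. Deforming $r$ linearly to $\pi/2$, we recognize the suspension of $p\mapsto q(p)$. It remains to compute $\deg q$.

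The fixed points of $q$ are the critical points of $f$ in $\Omega$. At such a point $\mathrm{Id}-dq=2\varepsilon\nabla^2f/|f|$. The Lefschetz formula and Morse theory give
$$1-\deg q=\sum\operatorname{sign}\det\nabla^2f=\chi(\overline\Omega)=\tfrac12\chi(\Sigma)=1-g .$$
So $\deg q=g\neq0$. $\square$

By these two lemmas, $\mathcal K(\Sigma):=\mathcal C_0\cup\{\Omega_{a,t}\}$ is compact, admissible and contained in $\mathfrak M_{W(\Sigma)}$. This applies in particular to the Clifford torus, whence
$$\omega\le W(\Sigma)\qquad\text{and}\qquad4\pi<\omega\le2\pi^2<8\pi.\tag{II.2}$$

## III. Construction of Palais–Smale Sequences

For a $C^1$ vector field $X$ tangent to $S^3$, let $\|X\|:=\|X\|_\infty+\|\nabla X\|_\infty$ and
$$\operatorname{Per}'(E)X:=\int_{\partial^*E}\operatorname{div}_\tau X,\qquad \operatorname{div}_\tau X:=\operatorname{div}X-\nu\cdot\nabla_\nu X .$$
We call $(E_j)$ a **Palais–Smale sequence** if
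$$\operatorname{Per}(E_j)\to\omega\qquad\text{and}\qquad\varepsilon_j:=\sup_{\|X\|\le1}|\operatorname{Per}'(E_j)X|\to0 .$$

Let $\Psi_X(x):=(x+X(x))/|x+X(x)|$. There is $\tau_0\in(0,1)$ such that, for $\|X\|\le\tau_0$, this map is a diffeomorphism with Jacobian at most $2$. Its tangential Jacobian is a smooth function of $(x,\nu,X,\nabla X)$. Hence, for $E\in\mathfrak M_\omega$,
$$|\operatorname{Per}(\Psi_X(E))-\operatorname{Per}(E)-\operatorname{Per}'(E)X|\le C_0\|X\|^2,\qquad|\operatorname{Per}'(E)X|\le C_0\|X\|.\tag{III.1}$$

The first variation is not continuous in $L^1$, but its jumps are controlled by those of the perimeter. This is a quantitative form of Reshetnyak's continuity theorem.

**Lemma III.1. [Almost continuity of the first variation.]** *Let $E_j\to E$ in $\mathfrak M_\omega$, with $\operatorname{Per}(E)>\omega-\sigma$. Then, for a universal constant $C_1$,*
$$\limsup_j|\operatorname{Per}'(E_j)X-\operatorname{Per}'(E)X|\le C_1\sqrt\sigma\,\|X\| .$$

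**Proof of lemma III.1.** The flux of any continuous vector field through $\partial^*E_j$ converges to its flux through $\partial^*E$. Choose a continuous field $N$ with $|N|\le1$ and $\int_{\partial^*E}N\cdot\nu>\omega-\sigma$. For $F=E$, and for $F=E_j$ with $j$ large,
$$\int_{\partial^*F}|\nu-N|^2\le2\int_{\partial^*F}(1-N\cdot\nu)\le2\sigma .$$
Now $\operatorname{div}_\tau X$ differs from $(\operatorname{div}X-N\cdot\nabla_NX)\,N\cdot\nu$ by at most $C\|X\||\nu-N|$. The integral of the latter expression is a flux, so it converges. The Cauchy–Schwarz inequality concludes the proof. $\square$

**Proposition III.1. [Deformation in one step.]** *Every admissible set $\mathcal K\subset\mathfrak M_\omega$ contains a Palais–Smale sequence.*

**Proof of proposition III.1.** Suppose not. Then there is $\eta>0$ such that every $E\in\mathcal K$ with $\operatorname{Per}(E)>\omega-\eta$ has a field $X_E$ with $\|X_E\|\le1$ and $\operatorname{Per}'(E)X_E<-2\eta$. Fix $\sigma>0$, and then $\tau\in(0,\tau_0)$, such that
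$$\sigma<\min(\eta,\omega-4\pi),\qquad C_1\sqrt\sigma<\eta,\qquad C_0\tau\le\min(\eta/2,\sigma/4).$$
Let $\kappa:=\frac12\min(\tau\eta,\sigma)$. We show that $\mathfrak M_{\omega-\kappa}$ is admissible, contrary to the definition of $\omega$. The point is that $\kappa$ has been fixed before $\delta$.

Let $\delta>0$ and consider the compact set $\mathcal K':=\mathcal K\setminus\mathcal O_\delta(\mathfrak M_{\omega-\sigma})$. By lemma III.1, each $E\in\mathcal K'$ is the centre of an open ball $U_E\subset L^1$, of radius less than $\delta/2$, such that
$$\operatorname{Per}'(F)X_E<-\eta\qquad\text{for all }F\in U_E\cap\mathfrak M_\omega .$$
Cover $\mathcal K'$ by finitely many balls $U_{E_i}$. Choose continuous functions $\chi_i\ge0$ on $L^1$, supported in $U_{E_i}$, with $\sum\chi_i\le1$ everywhere and $\sum\chi_i=1$ on $\mathcal K'$. Define
$$Y(u):=\tau\sum_i\chi_i(u)X_{E_i},\qquad T(u):=u\circ\Psi_{Y(u)}^{-1}.$$
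The map $T:L^1\to L^1$ is continuous. It is the identity on $\mathcal O_{\delta/2}(\mathcal C_0)$, because $\mathcal C_0\subset\mathfrak M_{\omega-\sigma}$.

If $E\in\mathcal K'$, then (III.1) gives
$$\operatorname{Per}(T(E))\le\omega-\tau\eta+C_0\tau^2\le\omega-\kappa .$$
If $E\in\mathcal K\setminus\mathcal K'$, choose $F\in\mathfrak M_{\omega-\sigma}$ at distance less than $\delta$ from $E$. Then $T(E)$ is at distance less than $2\delta$ from $\Psi_{Y(E)}(F)$, whose perimeter is at most $\omega-\sigma+2C_0\tau\le\omega-\kappa$.

So $T$ maps $\mathcal K$ into the open set $\mathcal O_{2\delta}(\mathfrak M_{\omega-\kappa})$. By compactness it maps $\mathcal O_{\delta'}(\mathcal K)$ into the same set for some $\delta'<\delta/2$. Take a $\delta'$-sweep-out $\gamma$ in $\mathcal O_{\delta'}(\mathcal K)$. Then $T\circ\gamma$ has the same boundary values, so it is a $2\delta$-sweep-out in $\mathcal O_{2\delta}(\mathfrak M_{\omega-\kappa})$. As $\delta$ is arbitrary, $\mathfrak M_{\omega-\kappa}$ is admissible. $\square$

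## IV. The Palais–Smale Condition below $8\pi$

### IV.1 Flat limits

Let $F$ be a subset of $\mathbb R^3$ and $U$ a varifold in $\mathbb R^3$. We call $(F,U)$ a **limit pair** if there are sets $F_j$, of finite perimeter in balls exhausting $\mathbb R^3$, such that $F_j\to F$ in $L^1_{loc}$, $|\partial^*F_j|\to U$, and for every $R$
$$\sup\Big\{\Big|\int_{\partial^*F_j}\operatorname{div}_\tau X\Big|\ ;\ X\in C^1_c(B_R),\ |\nabla X|\le1\Big\}\to0.\tag{IV.1}$$
By lower semicontinuity of the perimeter, $F$ is locally constant outside the support of $U$.

The next lemma follows the argument of Allard's strong constancy lemma [All2] and keeps track of a parity.

**Lemma IV.1. [Multiplicity one.]** *Let $(F,\theta|P|)$ be a limit pair, where $P$ is a plane and $0<\theta<2$. Then $\theta=1$ and $F$ is a half-space bounded by $P$.*

**Proof of lemma IV.1.** Take $P=\{x_3=0\}$ and let $D$ be its unit disc. After passing to a subsequence, choose a generic $h\in(1,2)$ for which the slices of $F_j$ at heights $\pm h$ converge in $L^1(D)$ to those of $F$. Let $S_j:=\partial^*F_j\cap(D\times(-h,h))$, and let $N_j(y)$ be the number of points of $S_j$ above $y\in D$. By (F2), outside a set of measure $o(1)$, the integer $N_j$ is odd if $F$ is a half-space and even otherwise. It therefore suffices to prove that $f_j:=N_j-\theta$ tends to $0$ locally in measure.

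The area formula gives $\int_DN_j\xi=\int_{S_j}\xi\,|\nu_3|$ for $\xi=\xi(x_1,x_2)$. Hence $f_j$ is bounded in $L^1(D)$ and tends to $0$ as a distribution.

Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. For $Y\in C^1_c(D,\mathbb R^2)$, the field $X=\chi(x_3)(Y,0)$ satisfies
$$\big|\operatorname{div}_\tau X-|\nu_3|\operatorname{div}Y\big|\le C\|\nabla Y\|_\infty\,(|x_3|+|\nu_1|+|\nu_2|).$$
The integral of the last factor over $S_j$ tends to $0$, by varifold convergence. With (IV.1) we obtain
$$\Big|\int_Df_j\operatorname{div}Y\Big|\le o(1)\,\|\nabla Y\|_\infty$$
uniformly in $Y$. By the Hahn–Banach theorem, $\nabla f_j=\operatorname{div}R_j$ in $D$ for matrix-valued measures $R_j$ whose mass tends to $0$.

For $\zeta\in C_c^\infty(D)$ we get
$$\nabla(\zeta f_j)=\operatorname{div}(\zeta R_j)+b_j,\qquad b_j:=f_j\nabla\zeta-R_j\nabla\zeta .$$
The measures $b_j$ have bounded mass and tend weakly to $0$. Mollify this identity at a scale so small that $\zeta f_j$ changes by $o(1)$ in $L^1$, and keep the same notation. Taking the divergence and convolving with $\Gamma$ gives
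$$\zeta f_j=\operatorname{div}\operatorname{div}\big(\Gamma*(\zeta R_j)\big)+\nabla\Gamma*b_j .$$
The first term tends to $0$ in measure by (F4). The second is precompact in $L^1_{loc}$, because $\nabla\Gamma\in L^1_{loc}$, and so it tends to $0$ there. $\square$

### IV.2 Convergence to a smooth minimal surface

**Proposition IV.1. [Compactness.]** *Every Palais–Smale sequence has a subsequence converging in $L^1$ to a set whose boundary is a smooth embedded minimal surface of area $\omega$.*

**Proof of proposition IV.1.** We may assume that $E_j\to E$ and $|\partial^*E_j|\to V$. The varifold $V$ is stationary and its weight $\mu$ has mass $\omega<8\pi$. By (F3a), $\Theta<2$ everywhere.

In normal coordinates at a point $p$, the metric differs from the Euclidean one by $O(|x|^2)$ and its derivatives are $O(|x|)$. So, for $r\le1$ and $X\in C^1_c(B_r)$, computing with the Euclidean metric,
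$$\Big|\int_{\partial^*E_j}\operatorname{div}_\tau X\Big|\le C\big(\varepsilon_j+r^2\,\mathcal H^2(\partial^*E_j\cap B_r)\big)\|\nabla X\|_\infty.\tag{IV.2}$$
The left side scales like an area under dilations preserving $\|\nabla X\|_\infty$. A diagonal argument, with $j$ chosen large for each dilation, shows that every blow-up of $(E,V)$ is a limit pair. In the same way, every blow-up of a limit pair is a limit pair. Blow-ups exist by monotonicity and (F2).

**Step 1: $\Theta>0$ $\mu$-almost everywhere.** We project onto the coordinate planes, as De Philippis and Pigati do for the anisotropic Michael–Simon inequality [DP]; see also [FT].

Let $p\in\operatorname{supp}\mu$ with $\Theta(p)=0$, and use normal coordinates at $p$. For small $r$ put $s:=2\mu(\overline B_{2r})=o(r^2)$. For $j$ large, $\mathcal H^2(\partial^*E_j\cap B_{2r})<s$. Choose compact sets $K_j\subset\partial^*E_j\cap B_r$ omitting an area at most $1/j$.

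Let $\pi_i$ be the projection along the $i$-th axis. Then $|\pi_i(K_j)|<s$. Lemma A.1 gives smooth functions $v_i$ on the plane with
$$0\le\nabla^2v_i\le I,\qquad|\nabla v_i|\le\sqrt s,\qquad\Delta v_i\ge1\ \text{ on }\pi_i(K_j).$$
For every unit normal $\nu$,
$$\operatorname{div}_\tau\nabla(v_i\circ\pi_i)=\Delta v_i-\nabla^2v_i(\pi_i\nu,\pi_i\nu)\ge\nu_i^2\,\Delta v_i .$$
Hence $G:=\sum_i\nabla(v_i\circ\pi_i)$ satisfies $\operatorname{div}_\tau G\ge0$ everywhere and $\operatorname{div}_\tau G\ge1$ on $K_j$.

Take a cut-off $\zeta\in C_c^\infty(B_{2r},[0,1])$, equal to $1$ on $B_r$, with $|\nabla\zeta|\le2/r$. The field $X=\zeta G$ satisfies $|\nabla X|\le C$ and $\operatorname{div}_\tau X\ge\mathbf 1_{K_j}-6\sqrt s/r$. Inserting it in (IV.2) and letting $j\to\infty$ gives
$$\mu(B_r)\le C\Big(r^2+\frac{\sqrt s}r\Big)s=o\big(\mu(B_{3r})\big)\qquad\text{as }r\to0 .$$
By iteration, $\mu(B_r(p))=o(r^3)$. The points with this property form a $\mu$-null set, since any subset of $S^3$ is covered by $Cr^{-3}$ balls of radius $r$ centred on it.

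**Step 2: $\Theta\ge1$ on the support.** By step 1 and (F3b), the blow-up of $V$ at $\mu$-a.e. point is a plane with multiplicity in $(0,2)$. Lemma IV.1 gives $\Theta=1$ $\mu$-a.e. Upper semicontinuity gives the claim.

**Step 3: $\Theta=1$ on the support.** Let $(F,U)$ be a blow-up of $(E,V)$ at $p\in\operatorname{supp}\mu$. Let $(F',U')$ be a blow-up of $(F,U)$ at a point $z\ne0$ of the support of $U$. By (F3c), $U'$ is a finite sum of half-planes with common edge $\mathbb Rz$. Their multiplicities lie in $[1,2)$ and add up to $2\Theta_U(z)<4$.

Blow up once more at an interior point of each half-plane. By lemma IV.1, each has multiplicity one and separates $F'$ from its complement. Their number is therefore even, hence equal to two, and $\Theta_U(z)=1$.

By (F3d), the cone $U$ is smooth with multiplicity one away from its vertex. Its link is then a disjoint union of great circles of $S^2$, that is, a single one. So $U$ is a plane with multiplicity one, and $\Theta(p)=1$.

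By (F3d) again, $V$ is a smooth embedded minimal surface of area $\omega$. The set $E$ is locally constant away from it. By lemma IV.1, applied to the blow-up at any of its points, $E$ lies on exactly one side of it. $\square$

Propositions III.1 and IV.1 combine into the following statement.

**Corollary IV.1.** *Every admissible set $\mathcal K\subset\mathfrak M_\omega$ contains a set whose boundary is a smooth embedded minimal surface of area $\omega$.* $\square$

## V. The Willmore Conjecture

### V.1 Surfaces whose energy equals the width

The deformation in the next proof is taken from [MN], and its last step is Urbano's argument [Urb].

**Lemma V.1. [Rigidity.]** *A closed connected embedded surface $\Sigma$ of genus $g\ge1$ with $W(\Sigma)=\omega$ is a conformal image of the Clifford torus.*

**Proof of lemma V.1.** By corollary IV.1, $\mathcal K(\Sigma)$ contains a set of perimeter $\omega>4\pi$. It must be some $\Omega_{a,t}$, and by lemma II.2 the surface $\phi_a(\Sigma)$ is minimal. We may thus assume that $\Sigma$ itself is minimal, with area $\omega$.

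**Step 1: the maximum is unique.** For a unit vector $e$, the function $e\cdot\nu$ is not identically zero. Otherwise the field $e-(e\cdot x)x$ would be tangent to $\Sigma$. Then $\Sigma$ would be a union of meridians from $-e$ to $e$, smooth at $e$, hence a great sphere.

Since $\Sigma$ is minimal, $\phi_a(\Sigma)$ has mean curvature $2a\cdot\nu/(1-|a|^2)$. Lemma II.2 now gives
$$\operatorname{Per}(\Omega_{a,t})<\omega\qquad\text{for }(a,t)\ne(0,0).\tag{V.1}$$

**Step 2: the index is at most five.** The second variation of area is $Q(u)=\int_\Sigma|\nabla u|^2-(|A|^2+2)u^2$. From $\Delta\nu=-|A|^2\nu$ we get
$$Q(t+e\cdot\nu)=-t^2\int_\Sigma|A|^2-2\int_\Sigma(t+e\cdot\nu)^2,$$
which is negative definite in $(e,t)\in\mathbb R^4\times\mathbb R$.

Suppose that the index of $Q$ is at least six. Then there is a smooth $u$ with $Q(u)<0$ which is $Q$-orthogonal to all the functions $t+e\cdot\nu$. Let $\xi_s$ be the flow of a smooth extension of $u\nu$ to $S^3$.

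Near the origin of $\mathbb R^6$, the function $(a,t,s)\mapsto\operatorname{Per}(\xi_s(\Omega_{a,t}))$ is smooth. The origin is a critical point, with negative definite Hessian $Q(t-2a\cdot\nu+su)$. So this function is less than $\omega$ in a punctured neighbourhood of the origin.

Choose a small continuous function $s(a,t)$, supported close to $(0,0)$, with $s(0,0)\ne0$. The family $\xi_{s(a,t)}(\Omega_{a,t})$ agrees with the canonical one away from $(0,0)$, so together with $\mathcal C_0$ it forms an admissible set. By (V.1) and the preceding paragraph, all its elements have perimeter less than $\omega$. This contradicts corollary IV.1.

**Step 3: conclusion.** The coordinates of $\nu$ are four independent eigenfunctions of $-\Delta-|A|^2-2$, with eigenvalue $-2$. The first eigenvalue is simple, with an eigenfunction $u_1>0$. By step 2 there is no other negative eigenvalue. Hence
$$\int_\Sigma u\,u_1=0\quad\Longrightarrow\quad\int_\Sigma|A|^2u^2\le\int_\Sigma|\nabla u|^2,$$
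with equality only if $-\Delta u=|A|^2u$.

The map $a\mapsto\int_\Sigma u_1\phi_a\big/\int_\Sigma u_1$ extends continuously to $\overline{B^4}$, with value $-a$ on the boundary. It therefore has a zero $a$. Apply the inequality to the coordinates of $\phi_a$ and sum. With the Gauss–Bonnet theorem and (V.1),
$$2\omega+8\pi(g-1)=\int_\Sigma|A|^2\le\int_\Sigma|\nabla\phi_a|^2=2\operatorname{Per}(\Omega_{a,0})\le2\omega .$$
Since $g\ge1$, equality holds throughout. So $a=0$ and $|A|^2x=-\Delta x=2x$. Thus $|A|^2\equiv2$, and $\Sigma$ is a Clifford torus by (F1). $\square$

### V.2 End of the proof

**Theorem V.1.** *Let $\Phi$ be a smooth immersion into $S^3$ of a closed connected oriented surface of genus $g\ge1$. Then*
$$W(\Phi)\ge2\pi^2 .$$
*Equality holds if and only if $\Phi$ is an embedding onto a conformal image of the Clifford torus $S^1(1/\sqrt2)\times S^1(1/\sqrt2)$.*

**Proof of theorem V.1.** Corollary IV.1, applied to $\mathfrak M_\omega$, gives a closed embedded minimal surface $\Sigma_*$ with $W(\Sigma_*)=\omega\in(4\pi,8\pi)$. Each component has energy at least $4\pi$, so $\Sigma_*$ is connected. It is not a great sphere, so its genus is positive by (F1). Lemma V.1 shows that $\omega=2\pi^2$.

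If $\Phi$ is not an embedding, then $W(\Phi)\ge8\pi>2\pi^2$ by (F1). If it is an embedding, the inequality is (II.2) and the equality case is lemma V.1. Conversely, every conformal image of the Clifford torus has energy $2\pi^2$. $\square$

### V.3 Comparison with the earlier proofs

The geometric plan is that of [MN]: canonical family, degree equal to the genus, index five, and Urbano's theorem. The following parts of their proof are no longer needed.

* The passage between continuous and discrete families, the control of mass concentration, and Pitts's existence and regularity theory are replaced by sections III and IV and the appendix.
* The canonical family is not extended to the boundary of its parameter space. The expansion (II.1) is enough.
* The topological argument excluding great spheres is replaced by lemma II.1.
* No separate compactness theorem is needed to find a minimal surface of positive genus and least area, since $\Sigma_*$ is one.

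Unlike the scheme of [Riv], the proof involves no viscosity parameter, no degenerating conformal structure and no branch point. It does use Allard's classical theorems (F3), which the genus one proof of [NW] avoids. The bound $\omega<8\pi$ is essential in section IV, and nothing is claimed about regularity at higher levels, or about the width for Gauss maps defined in [Riv].

## A. Appendix: Convex Functions Adapted to a Small Set

The following lemma is a convex counterpart of the Lipschitz functions that Alberti, Csörnyei and Preiss attach to small planar sets [ACP]. The way second differences pass to the convex envelope is classical; see [KK].

**Lemma A.1.** *Let $K\subset\mathbb R^2$ be compact, with $|K|<s$. There is a smooth function $v$ on $\mathbb R^2$ such that $0\le\nabla^2v\le I$ and $|\nabla v|\le\sqrt s$ everywhere, and $\Delta v\ge1$ on $K$.*

**Proof of lemma A.1.** Choose a bounded nonempty open set $U\supset K$ with $|U|<s$. By (F5) there is a convex $\sqrt s$-Lipschitz function $\psi$ with $\det\nabla^2\psi=\pi s/|U|>1$ a.e. in $U$. Let $h$ be the convex envelope of $w:=|x|^2/2-\psi$, and put $v:=|x|^2/2-h$.

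Since $w$ is continuous and superlinear, every $x$ is a finite convex combination $\sum\lambda_ix_i$, with $\lambda_i>0$, such that $h(x)=\sum\lambda_iw(x_i)$. The function $h$ is then affine on the convex hull of the $x_i$. From $h(x\pm z)\le\sum\lambda_iw(x_i\pm z)$ we get
$$h(x+z)+h(x-z)\le2h(x)+|z|^2,$$
$$h(x+z)\le h(x)+x\cdot z+\tfrac12|z|^2+\sqrt s\,|z| .$$
The first inequality says that $v$ is convex. As $h$ is convex too, $v\in C^{1,1}$ and $0\le\nabla^2v\le I$. The second says that $v$ is $\sqrt s$-Lipschitz.

At almost every $x\in U$, the matrix $\nabla^2\psi(x)$ has an eigenvalue greater than $1$. Then $w$ has no supporting plane at $x$, so $h(x)<w(x)$ and the $x_i$ are not all equal. Thus $x$ is interior to a segment on which $h$ is affine, and $\nabla^2v(x)$ has the eigenvalue $1$ whenever it exists. Hence $\Delta v\ge1$ a.e. in $U$. Mollifying $v$ at a scale smaller than $\operatorname{dist}(K,\partial U)$ completes the proof. $\square$
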